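\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{dfn}{Definition}[section]
\newtheorem{them}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{Que}[dfn]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\title{Quadratic growth of positive hyperbolic orbits in non-degenerate three-dimensional Reeb flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a non-degenerate contact form on a closed connected three-manifold with at least three simple Reeb orbits. T. Shibata showed that it has a simple positive hyperbolic orbit, first on lens spaces of odd order and recently in general. M. Asaoka and T. Shibata found infinitely many such orbits when all stable and unstable manifolds meet transversely, and asked whether non-degeneracy alone is enough. We prove that it is. Moreover, the number of simple positive hyperbolic orbits of period at most $L$ is at least $cL^{2}$ for some $c>0$ and all large $L$. This rate is optimal: on $S^{3}$ and on every lens space we construct a non-degenerate contact form with infinitely many simple orbits, only $O(L^{2})$ of which have period at most $L$.
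\end{abstract}

\section{Introduction}

Throughout, $Y$ is a closed connected three-manifold, $\lambda$ is a smooth contact form on $Y$, and $\phi^{t}$ is the flow of the Reeb vector field $X_{\lambda}$, which is determined by $\lambda(X_{\lambda})=1$ and $i_{X_{\lambda}}d\lambda=0$. A periodic orbit is \emph{simple} if it is not a multiple cover of another one. The form $\lambda$ is \emph{non-degenerate} if $1$ is not an eigenvalue of the linearized return map of any periodic orbit, simple or not. Each periodic orbit is then \emph{positive hyperbolic}, \emph{negative hyperbolic} or \emph{elliptic}, according as the trace of this map is greater than $2$, less than $-2$, or in between. We write $N(L)$ for the number of simple orbits of period at most $L$, and $N_{+}(L)$ for the number of positive hyperbolic ones among them.

The total number of orbits obeys the following dichotomy.

\begin{them}[\cite{CDR,HT}]\label{twoinf}
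A non-degenerate contact form on $Y$ has either two or infinitely many simple orbits. If it has two, they are elliptic and $Y$ is $S^{3}$ or a lens space.
\end{them}

D. Cristofaro-Gardiner, M. Hutchings and D. Pomerleano \cite{CHP} found a simple positive hyperbolic orbit when $b_{1}(Y)>0$ and raised the problem of finding one when $b_{1}(Y)=0$. T. Shibata solved it in the following steps.

\begin{them}[\cite{S1}]\label{lens}
For odd $p\geq3$, no non-degenerate contact form on $L(p,q)$ has only negative hyperbolic simple orbits. If such a form has infinitely many simple orbits, one of them is positive hyperbolic.
\end{them}

\begin{them}[\cite{S2}]\label{one}
A non-degenerate contact form on $Y$ with at least three simple orbits has a simple positive hyperbolic orbit.
\end{them}

More is known if $\lambda$ is \emph{strongly non-degenerate}, which means that in addition all stable and unstable manifolds of hyperbolic orbits meet transversely.

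\begin{them}[\cite{AS}]\label{strong}
A strongly non-degenerate contact form on $Y$ with at least three simple orbits has infinitely many simple positive hyperbolic orbits.
\end{them}

This is a partial answer to the following question.

\begin{Que}[\cite{AS}]\label{quest}
If a non-degenerate contact form has infinitely many simple orbits, are infinitely many of them positive hyperbolic?
\end{Que}

Our main theorem answers Question \ref{quest} in full and gives a growth rate. It contains Theorems \ref{lens}, \ref{one} and \ref{strong}, and its proof does not use them.

\begin{them}\label{main}
Let $\lambda$ be a non-degenerate contact form on a closed connected three-manifold, with at least three simple orbits. Then
\begin{equation}\label{quad}
\liminf_{L\to\infty}\frac{N_{+}(L)}{L^{2}}>0 .
\end{equation}
\end{them}

\begin{cor}\label{dich}
A non-degenerate contact form on $Y$ either has exactly two simple orbits or satisfies $\liminf_{L\to\infty} N(L)/L^{2}>0$.
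\end{cor}

Corollary \ref{dich} settles the non-degenerate case of the quadratic growth conjecture recorded in \cite{OP}; see \cite{Al} for geodesic flows on $S^{2}$. Neither estimate can be improved, even on the manifolds of Theorem \ref{lens}.

\begin{them}\label{sharp}
On $S^{3}$ and on every lens space there are a non-degenerate contact form and constants $c,C>0$ such that
$cL^{2}\leq N_{+}(L)\leq N(L)\leq CL^{2}$ for all large $L$.
\end{them}

The proof of Theorem \ref{main} starts from a broken book decomposition of V. Colin, P. Dehornoy and A. Rechtman \cite{CDR}, as does the proof of Theorem \ref{strong}. Without transversality, the invariant manifolds of the broken binding may coincide or have arbitrary tangencies. If coinciding branches close up into a cycle, we find the orbits by minimizing an action near the cycle. If they do not, we show that the topological entropy is positive. If the broken binding is empty, we puncture a page so that the return map has a mapping class of infinite order.

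Several ideas come from earlier work. The use of area to force heteroclinic intersections is due to Hofer, Wysocki and Zehnder \cite[Proposition 7.5]{HWZ}. Coinciding and crossing invariant manifolds are analysed in \cite[Section 4]{CDR}, and Lemmas \ref{cut} and \ref{stretch} are a one-sided variant of that analysis. The minimization follows Aubry--Mather theory \cite{Ba}. The annular cover of a Dehn twist is used as in Le Calvez \cite{LC}, and counting orbits by rotation numbers goes back to Neumann \cite{N}. Versions of Proposition \ref{katok} and of the parity argument in Lemma \ref{count} appear in \cite{AS}.

\section{Preliminaries}

Until the proof of Corollary \ref{dich}, $\lambda$ is non-degenerate. In particular $N(L)$ is finite. A \emph{section} is an immersed compact connected surface whose boundary covers periodic orbits and whose interior is embedded and transverse to $X_{\lambda}$. On its interior, $d\lambda$ is an area form of finite total area. We use the existence of broken books in the following form.

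\begin{them}[{\cite[Theorem 1.1 and Section 2]{CDR}; see also \cite[Section 2.2]{CM}}]\label{book}
There are a finite union $K$ of periodic orbits, a union $K_{b}\subset K$ of hyperbolic orbits, and a properly embedded surface $\Sigma\subset Y\setminus K$, which is the disjoint union of the interiors of finitely many sections, with the following properties.
\begin{enumerate}
\item Every orbit in $Y\setminus K$ meets $\Sigma$.
\item If $K_{b}=\emptyset$, then $\Sigma$ is connected, and its points return to it in bounded forward and backward time.
\item A forward (resp.\ backward) half-orbit in $Y\setminus K$ which misses $\Sigma$ lies in the stable (resp.\ unstable) manifold of an orbit in $K_{b}$.
\item Small local stable and unstable manifolds of the orbits in $K_{b}$ miss $\Sigma$.
\end{enumerate}
\end{them}

Here $K_{b}$ is the broken binding. The surface $\Sigma$ is one page if $K_{b}=\emptyset$, and the union of the rigid pages otherwise. Property 4 expresses that pages reach a broken orbit through its radial sectors, while its local invariant manifolds lie in the hyperbolic sectors.

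Let $f$ be the first return map of $\Sigma$. For $n\in\Z$, let $\Omega_{n}\subset\Sigma$ be the domain of $f^{n}$, and let $\tau_{n}$ be the corresponding flow time. Since $\Sigma$ is transverse to the flow and closed in the invariant set $Y\setminus K$, each $\Omega_{n}$ is open and $f^{n}:\Omega_{n}\to\Omega_{-n}$ is a diffeomorphism. For the same reason, $|\tau_{n}(z)|\to\infty$ when $z\in\Omega_{n}$ tends to a point of $\Sigma\setminus\Omega_{n}$. We have
\begin{equation}\label{exact}
(f^{n})^{*}\lambda-\lambda=d\tau_{n}.
\end{equation}
Periodic orbits of $f$ correspond bijectively to simple Reeb orbits outside $K$.

We shall obtain (\ref{quad}) from one of the next two statements. Euler's function is denoted by $\varphi$.

\begin{lem}\label{count}
Let $m\geq1$ and $C>0$. Suppose that for every even $q\geq4$ the map $f^{m}$ has at least $\varphi(q)$ orbits of minimal period $q$ on which $\mathrm{tr}\,df^{mq}>2$ and $\tau_{mq}\leq Cq$. Then (\ref{quad}) holds.
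\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{count}]
Let $z$ lie on such an orbit and let $r$ be its minimal period under $f$. Then $q=r/\gcd(r,m)$, and $mq/r=m/\gcd(r,m)$ is prime to $q$, hence odd. So $df^{mq}(z)$ is an odd power of $df^{r}(z)$, and the simple Reeb orbit through $z$ is positive hyperbolic. Its period is at most $Cq$, and it contains at most $m$ orbits of $f^{m}$. Therefore
\[
N_{+}(L)\geq\frac1m\sum_{2\leq j\leq L/2C}\varphi(2j).
\]
Now use $\varphi(2j)\geq\varphi(j)$ and $\sum_{j\leq n}\varphi(j)\sim3n^{2}/\pi^{2}$.
\end{proof}

\begin{prp}\label{katok}
If $\phi^{t}$ has positive topological entropy, then $N_{+}(L)\geq e^{aL}$ for some $a>0$ and all large $L$.
\end{prp}

\begin{proof}[\bf Proof of Proposition \ref{katok}]
By Katok's theorem \cite{K} in its version for three-dimensional flows (see \cite{LY,LS}), there is a horseshoe. This is a compact hyperbolic set on which the flow is a suspension of an irreducible subshift of finite type with positive entropy. Orient the unstable line bundle over the base of the suspension, which is a Cantor set. The return map multiplies this orientation by a locally constant sign. After recoding, the subshift is the edge shift of a finite graph and the sign depends only on the current edge.

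Choose two distinct first-return loops $\alpha,\beta$ at a vertex. Take a primitive cyclic word of length $k\geq2$ in $\alpha,\beta$ and double each letter. The new cyclic word is primitive and determines the old one. It defines a simple hyperbolic orbit of period $O(k)$, which is positive because each edge is used an even number of times. The number of these words grows exponentially in $k$.
\end{proof}

To detect entropy we use lengths of curves, counted with multiplicity, in a fixed metric on $Y$.

\begin{lem}\label{yomdin}
Let $c$ be a smooth compact path in $\Sigma$, let $B\subset\Sigma$ be compact, and let $a,C>0$. Suppose that for every large $k$ there are non-overlapping subpaths $c_{i}$ of $c$ and integers $n_{i}\geq0$ such that $c_{i}\subset\Omega_{n_{i}}$, $\tau_{n_{i}}\leq Ck$ on $c_{i}$, and the parts of the paths $f^{n_{i}}(c_{i})$ in $B$ have total length at least $e^{ak}$. Then $\phi^{t}$ has positive topological entropy.
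\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{yomdin}]
Consider the area, with multiplicity, of the map $(s,t)\mapsto\phi^{t}(c(s))$ for $0\leq t\leq Ck+1$. The field $X_{\lambda}$ is uniformly transverse to $\Sigma$ along $B$. Hence the regions $\tau_{n_{i}}\leq t\leq\tau_{n_{i}}+1$ over the $c_{i}$ contribute at least a constant times $e^{ak}$. The whole area is at most a constant times $\int_{0}^{Ck+1}\mathrm{length}(\phi^{t}c)\,dt$. Thus $\limsup_{t\to\infty}t^{-1}\log\mathrm{length}(\phi^{t}c)>0$. By Yomdin's theorem \cite{Yo}, this number is a lower bound for the entropy of a $C^{\infty}$ flow.
\end{proof}

We also need the topological form of the Poincar\'e--Birkhoff theorem.

\begin{them}[\cite{Ca,G}]\label{PB}
Let $\Phi$ be a homeomorphism of the closed annulus, isotopic to the identity, with a lift which moves the two boundary lines in opposite directions. If $\Phi$ has no fixed point, then some essential simple closed curve in the interior is disjoint from its image.
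\end{them}

In the rest of this section we assume $K_{b}\neq\emptyset$. Put $S=\Sigma\setminus\Omega_{1}$ and $U=\Sigma\setminus\Omega_{-1}$. A stable \emph{branch} of an orbit $\gamma\subset K_{b}$ is a component of $W^{s}(\gamma)\setminus\gamma$. It is a cylinder whose space of orbits is a circle. By Theorem \ref{book}, each orbit of the branch has a last intersection with $\Sigma$, which depends smoothly on the orbit, and $S$ consists of these points. So $S$ is a finite disjoint union of smooth circles, one for each stable branch. The same holds for $U$ and the unstable branches. Orient each circle so that it is homotopic, in its invariant manifold, to $\gamma$ or $\gamma^{2}$. Since $d\lambda$ vanishes on that manifold, $\lambda$ has positive integral over the circle.

A component $Z$ of $U$ is a \emph{connection} if, for some $n\geq0$, we have $Z\subset\Omega_{n}$ and $f^{n}(Z)$ is a component of $S$. Otherwise $Z$ is \emph{free}.

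\begin{lem}\label{free}
A free component of $U$ meets $\Omega_{n}$ for every $n\geq0$. Similarly, if a component $Z$ of $S$ misses $\Omega_{-n}$, then for some $0\leq k<n$ we have $Z\subset\Omega_{-k}$ and $f^{-k}(Z)$ is a component of $U$.
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{free}]
Let $Z$ be a component of $U$, and suppose that there is a largest $k\geq0$ with $Z\cap\Omega_{k}\neq\emptyset$. Then $f^{k}(Z\cap\Omega_{k})\subset S$. If $Z\subset\Omega_{k}$, then $Z$ is a connection. If not, take an arc $J\subset Z\cap\Omega_{k}$ from a fixed point $z_{0}$ to a point $z$ which approaches $Z\setminus\Omega_{k}$. By (\ref{exact}),
\[
\int_{f^{k}(J)}\lambda-\int_{J}\lambda=\tau_{k}(z)-\tau_{k}(z_{0})\longrightarrow\infty .
\]
But both integrals are bounded, since $J$ and $f^{k}(J)$ are embedded arcs in the compact one-manifolds $U$ and $S$. This proves the first assertion. The second follows by reversing time.
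\end{proof}

Each component $Z$ of $S$ or of $U$ has two \emph{sides} in $\Sigma$. For a side $\sigma$, choose coordinates $(\theta,y)$ near $Z$, with $\theta\in\R/\Z$, such that $Z=\{y=0\}$ is oriented by $\theta$, $d\lambda=\pm dy\wedge d\theta$, and $y>0$ on $\sigma$. On the other side we use $(\theta,-y)$. The sets
\[
V_{\sigma}(\eps)=\{0<y\leq\eps\}
\]
are the \emph{collars} of $\sigma$. Collars of sides of $U$ are always taken so thin that they miss $U$ and each other.

\begin{lem}\label{passage}
Let $\sigma$ be a side of a component of $S$, or a side of a connection. There are a side $\sigma^{+}$ of a component of $U$, an integer $k\geq1$ and a collar $V_{\sigma}(\eps)\subset\Omega_{k}$ which $F_{\sigma}=f^{k}$ maps into a collar of $\sigma^{+}$. The map $F_{\sigma}$ has degree one in $\theta$ and preserves $dy\wedge d\theta$, and any lift $(\theta,y)\mapsto(\theta',y')$ satisfies:
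\begin{enumerate}
\item $y'\to0$ and $\theta'-\theta\to+\infty$ uniformly as $y\to0$;
\item $\partial\theta'/\partial y<0$.
\end{enumerate}
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{passage}]
First let $\sigma$ be a side of the circle $Z\subset S$ given by a stable branch of $\gamma$. A smooth planar saddle is $C^{1}$-linearizable \cite{Ha}. So near $\gamma$, on a double cover if $\gamma$ is negative hyperbolic, there are $C^{1}$ coordinates $(t,u,v)\in\R/\Z\times(-2,2)^{2}$ in which the oriented orbits are those of $\partial_{t}-\mu u\partial_{u}+\mu v\partial_{v}$, with $\mu>0$. Choose signs so that the branch is $\{v=0,\,u>0\}$ and $\sigma$ corresponds to $v>0$. The flow takes $(t,1,w)$ to $(t-\mu^{-1}\log w,w,1)$ for small $w>0$. Write $\Pi(t,w)=(t-\mu^{-1}\log w,w)$.

Both $Z$ and $\{u=1,\,v=0\}$ meet each orbit of the branch once. Hence following the flow gives a $C^{1}$ diffeomorphism $\alpha$ from a neighborhood of $Z$ in $\Sigma$ to a neighborhood of this circle in $\{u=1\}$. In the same way we get a $C^{1}$ diffeomorphism $\beta$ from a neighborhood of $\{u=0,\,v=1\}$ in $\{v=1\}$ to a neighborhood of a component of $U$. Both respect the orientations of the circles. Set $F_{\sigma}=\beta\circ\Pi\circ\alpha$. The number of intersections of $\Sigma$ with the orbit segment from $z$ to $F_{\sigma}(z)$ is finite and locally constant in $z$. So $F_{\sigma}=f^{k}$ on a collar, for a single $k$.

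The formula for $\Pi$ gives the degree and assertion 1. It also shows that $F_{\sigma}$ preserves the orientation given by $dy\wedge d\theta$, and hence this form. The vector $d\alpha(\partial_{y})$ is bounded, and its $w$-component has a positive lower bound. Its image under $d\Pi$ therefore has bounded $w$-component, while its $t$-component tends uniformly to $-\infty$. Applying $d\beta$ gives assertion 2 on a thin collar.

For a side of a connection $Z$ with $f^{n}(Z)\subset S$, replace $\alpha$ by $\alpha\circ f^{n}$. This is again a diffeomorphism on a full neighborhood of $Z$. It respects the orientations of the circles by (\ref{exact}).
\end{proof}

A \emph{cycle} is a sequence $(\sigma_{i})_{i\in\Z/r\Z}$, $r\geq1$, of sides of connections with $\sigma_{i}^{+}=\sigma_{i+1}$.

\section{Proof of the results}

There are three cases: $K_{b}$ is empty, there is a cycle, or $K_{b}$ is non-empty and there is no cycle. We treat them in this order.

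\begin{prp}\label{open}
If $K_{b}=\emptyset$ and there are infinitely many simple orbits, then (\ref{quad}) holds.
\end{prp}

\begin{proof}[\bf Proof of Proposition \ref{open}]
We use standard facts on mapping classes, for which see \cite{FM}.

\emph{Step 1: a mapping class of infinite order.} Let $g_{0}$ be the genus of $\Sigma$. Choose a finite invariant set with more than $2g_{0}+2$ points, and an iterate $f^{m_{0}}$ which fixes it pointwise. As the return time is bounded, $f^{m_{0}}$ has finitely many fixed points. So we can add a periodic orbit whose points are not fixed by $f^{m_{0}}$. Let $\Sigma'$ be the complement of the resulting finite set.

If the mapping class of $f^{m_{0}}$ on $\Sigma'$ had finite order, Nielsen's theorem would represent it by a periodic homeomorphism. Filling in the punctures would give a non-trivial periodic orientation-preserving map of a closed surface of genus $g_{0}$ with more than $2g_{0}+2$ fixed points. This contradicts the Riemann--Hurwitz formula. So the class of $f$ on $\Sigma'$ has infinite order.

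By the Nielsen--Thurston classification, some iterate $g=f^{m}$ either has an invariant pseudo-Anosov component or is isotopic to a non-trivial multitwist. In the first case there are smooth simple closed curves $c,c'\subset\Sigma'$ such that the geometric intersection number of $g^{k}(c)$ and $c'$ grows exponentially. The curve $g^{k}(c)$ crosses a fixed compact annular neighborhood of $c'$ at least that many times. Lemma \ref{yomdin} and Proposition \ref{katok} then give (\ref{quad}).

\emph{Step 2: an annular cover.} Give $\Sigma'$ a complete hyperbolic metric of finite area, with universal cover $\mathbb{H}$. We may now assume that $g$ is isotopic to a non-empty product $D$ of non-zero powers of Dehn twists, supported in disjoint annuli around simple closed geodesics. Let $\ell\subset\mathbb{H}$ lift one of these geodesics, and let $T$ generate its stabilizer in the deck group. The complement of the lifted annuli has two components adjacent to the strip around $\ell$. There is a lift $\tilde D$, commuting with $T$, which is the identity on one of them and $T^{k}$ on the other, with $k\neq0$. Replacing $T$ by $T^{-1}$ if needed, we have $k\geq1$. Let $\tilde g$ be the lift of $g$ obtained from $\tilde D$ by the isotopy. It also commutes with $T$.

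The map $\tilde D$ is bi-Lipschitz, so it extends to the closed disk $\overline{\mathbb{H}}$. The map $\tilde g$ extends with the same boundary values. Indeed, remove small cusp neighborhoods which $g$ sends into fixed disjoint cusp neighborhoods. Over the remaining compact set, $\tilde g$ is at bounded distance from $\tilde D$. A removed horoball based at $\zeta$ is sent properly into a horoball based at $\tilde D(\zeta)$. In either family of horoballs, only finitely many have Euclidean diameter above a given positive number. Continuity at the boundary follows.

The quotient of $\overline{\mathbb{H}}\setminus\partial\ell$ by $T$ is a closed annulus. Each of the two components above has an ideal point outside $\partial\ell$. So $\tilde g$ has translation numbers $0$ and $k$ on the two boundary lines. For coprime integers $0<p<q$, put
\[
w_{p,q}=T^{-p}\tilde g^{\,q}.
\]
This map moves the two boundary lines in opposite directions. In particular its fixed point set in $\partial\mathbb{H}$ is exactly $\partial\ell$.

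\emph{Step 3: a fixed point of index $-1$.} By compactness, there is $M\geq1$ such that $w_{p,q}(z)=T^{jM}(z)$ has no solution in $\overline{\mathbb{H}}\setminus\partial\ell$ with $j\neq0$. Let $\Phi$ be the map induced by $w_{p,q}$ on the annulus $(\overline{\mathbb{H}}\setminus\partial\ell)/\langle T^{M}\rangle$. Its fixed points are interior and lift to fixed points of $w_{p,q}$.

Suppose that an essential simple closed curve in the interior is disjoint from its image. We may take it smooth. The two curves bound a compact annulus of positive area for the lift of $d\lambda$. By (\ref{exact}) and Stokes' theorem this area is zero, which is absurd. So $\Phi$ has a fixed point by Theorem \ref{PB}. All fixed points are non-degenerate, of index $\mathrm{sign}(2-\mathrm{tr}\,d\Phi)$, and the Lefschetz number of $\Phi$ is $0$. Hence $w_{p,q}$ has a fixed point $\tilde z_{p,q}$ whose projection $z_{p,q}\in\Sigma'$ satisfies $\mathrm{tr}\,dg^{q}>2$.

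\emph{Step 4: the orbits have period $q$ and are distinct.} A lift of a power of $g$ which preserves $\partial\ell$ lies in the abelian group $\langle T,\tilde g\rangle$, because the only deck transformations preserving $\partial\ell$ are the powers of $T$. Let $r$ be the minimal period of $z_{p,q}$ under $g$, and let $s$ be the lift of $g^{r}$ fixing $\tilde z_{p,q}$. Then $s^{q/r}=w_{p,q}$. So $s$ commutes with $w_{p,q}$ and preserves $\partial\ell$. Thus $s=T^{-j}\tilde g^{\,r}$ and $p=jq/r$, which forces $r=q$.

If $z_{p,q}$ and $z_{p',q}$ lie on one orbit of $g$, some lift of a power of $g$ sends $\tilde z_{p,q}$ to $\tilde z_{p',q}$. It conjugates $w_{p,q}$ to $w_{p',q}$, so it preserves $\partial\ell$. It therefore commutes with $w_{p,q}$, and $p=p'$. Since the return time is bounded, Lemma \ref{count} applies.
\end{proof}

\begin{prp}\label{cycle}
If there is a cycle, then (\ref{quad}) holds.
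\end{prp}

\begin{proof}[\bf Proof of Proposition \ref{cycle}]
Let $(\sigma_{i})_{i\in\Z/r\Z}$ be a cycle and put $F_{i}=F_{\sigma_{i}}$. The composition $G=F_{r-1}\circ\dots\circ F_{0}$ is a restriction of some $f^{m}$. We have no invariant annulus for $G$, so we use a constrained minimization and then show that the constraints are not attained.

\emph{Step 1: generating functions.} Fix lifts of the $F_{i}$. By Lemma \ref{passage}, there is $M_{0}>0$ with the following property. For $(\theta,\theta')$ in a neighborhood of $\{\theta'-\theta\geq M_{0}\}$, the relation $F_{i}(\theta,y)=(\theta',y')$ determines smooth positive functions $y=P_{i}(\theta,\theta')$ and $y'=P_{i}'(\theta,\theta')$. They are invariant under translation by $(1,1)$ and tend uniformly to $0$ as $\theta'-\theta\to\infty$. The form $P_{i}\,d\theta-P_{i}'\,d\theta'$ is closed, so it equals $dh_{i}$, and
\begin{equation}\label{gen}
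\partial_{1}h_{i}=P_{i},\qquad\partial_{2}h_{i}=-P_{i}',\qquad\partial_{1}\partial_{2}h_{i}<0 .
\end{equation}
The difference $h_{i}(\theta+1,\theta'+1)-h_{i}(\theta,\theta')$ is constant and tends to $0$ as $\theta'-\theta\to\infty$. So it vanishes.

Each $P_{i}$ has a positive minimum on any strip $M_{0}\leq\theta'-\theta\leq M'$. Hence we can choose successively $M_{0}<M_{1}<\dots<M_{r}$ such that, for all $i$, all $2\leq l\leq r$ and all $\theta''\geq\theta'+M_{0}$,
\begin{equation}\label{gaps}
\theta'-\theta\geq M_{l}\ \text{ and }\ P_{i+1}(\theta',\theta'')\leq P_{i}'(\theta,\theta')\quad\Longrightarrow\quad\theta''-\theta'\geq M_{l-1}.
\end{equation}
Fix an integer $M\geq rM_{r}$, and let $p,q$ be coprime with $q\geq4$ and $M<p/q<M+1$.

\emph{Step 2: an ordered minimizer.} Let $\mathcal{X}$ be the set of real sequences $(x_{j})_{j\in\Z}$ with $x_{j+rq}=x_{j}+p$ and $x_{j+1}-x_{j}\geq M_{0}$ for all $j$. Define
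\[
W(x)=\sum_{j=0}^{rq-1}h_{j}(x_{j},x_{j+1}).
\]
For $a,b\in\Z$, the map $(\Theta_{a,b}x)_{j}=x_{j+ra}-b$ preserves $\mathcal{X}$ and $W$. The set $\mathcal{X}$ is non-empty and compact modulo integer translations, so $W$ has a minimizer $\bar x$. Moreover $\mathcal{X}$ is closed under termwise minimum and maximum, and $\partial_{1}\partial_{2}h_{j}<0$ gives
\[
W(\min(x,x'))+W(\max(x,x'))\leq W(x)+W(x').
\]
Thus the minimum of two minimizers is a minimizer. The sequence $\Theta_{a,b}\bar x$ depends only on $ap-bq$, and it increases by $1$ when $ap-bq$ increases by $q$. So
\[
x=\min\{\Theta_{a,b}\bar x\mid ap-bq\geq0\}
\]
is the minimum of $q$ minimizers, and is a minimizer. By construction $\Theta_{a,b}x\geq x$ whenever $ap-bq\geq0$. Taking $(a,b)=(1,M)$ and $(-1,-M-1)$, we obtain
\begin{equation}\label{order}
M\leq x_{j+r}-x_{j}\leq M+1\qquad\text{for all }j.
\end{equation}

\emph{Step 3: the minimizer is interior.} Suppose $x_{j+1}-x_{j}\geq M_{l}$ with $l\geq2$. We can decrease $x_{j+1}$ and its periodic copies slightly and remain in $\mathcal{X}$. Hence
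\[
0\geq\frac{\partial W}{\partial x_{j+1}}=P_{j+1}(x_{j+1},x_{j+2})-P_{j}'(x_{j},x_{j+1}),
\]
and (\ref{gaps}) gives $x_{j+2}-x_{j+1}\geq M_{l-1}$. By (\ref{order}), among any $r$ consecutive gaps $x_{j+1}-x_{j}$ there is one of size at least $M_{r}$. It follows that every gap is at least $M_{1}>M_{0}$.

So $x$ is a critical point of $W$ with positive semidefinite Hessian. By (\ref{gen}), the points $z_{j}=(x_{j},P_{j}(x_{j},x_{j+1}))$ satisfy $F_{j}(z_{j})=z_{j+1}$. Thus $z_{0}$ is a periodic point of $G$ with rotation number $p/q$. Its minimal period is $q$, and different fractions give different orbits. The formula of MacKay and Meiss \cite{MM} for periodic Jacobi matrices reads
\[
\det\mathrm{Hess}\,W(x)=\bigl(\mathrm{tr}\,dG^{q}(z_{0})-2\bigr)\prod_{j=0}^{rq-1}\bigl(-\partial_{1}\partial_{2}h_{j}(x_{j},x_{j+1})\bigr).
\]
So the trace is at least $2$, and it is greater than $2$ by non-degeneracy. Finally, all gaps lie in $[M_{0},M+1]$. Hence the $z_{j}$ lie in compact subsets of the collars which do not depend on $p,q$, and $\tau_{mq}(z_{0})\leq Cq$ for a fixed $C$. Lemma \ref{count} applies.
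\end{proof}

For the last case, we first show that the stable manifolds cut every collar of a free circle. No assumption is made on tangencies.

\begin{lem}\label{cut}
Let $\sigma$ be a side of a free component $Z$ of $U$. There is $k\geq1$ such that no collar of $\sigma$ is contained in $\Omega_{k}$.
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{cut}]
Put $a=\int_{Z}\lambda>0$. There is $k$ with the following property: among any $k+1$ disjoint oriented embedded circles in $\Sigma$ with $\lambda$-integral at least $a/2$, there are two, $C$ and $C'$, such that $\pm(C-C')$ is the oriented boundary of an annulus in $\Sigma$. Indeed, disjoint non-contractible circles fall into a bounded number of oriented isotopy classes, and two in the same class bound such an annulus. A contractible one is the oriented boundary of a disk of area at least $a/2$. As $\Sigma$ has finite area, among sufficiently many of these disks two are nested.

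Suppose $V_{\sigma}(\eps)\subset\Omega_{k}$. By Lemma \ref{free}, $\Omega_{k}$ contains a small square $Q=\{|\theta-\theta_{0}|\leq\delta,\ |y|\leq\delta\}$ centered on $Z$. We choose numbers
\[
\min(\eps,\delta/2,\delta^{2},a/2)>\eps_{k}>\eps_{k-1}>\dots>\eps_{0}>0
\]
in this order, so that the circle $c_{i}=\{y=\eps_{i}\}$ misses $f^{j}(Q)$ and $f^{j}(c_{l})$ for all $1\leq j\leq k$ and all $l>i$. This is possible because these sets are compact and lie in the image of $f$, which misses $Z$.

Put $C_{i}=f^{i}(c_{i})$. Since $f$ is injective, $C_{i}$ misses both $C_{l}$ and $f^{l}(Q)$ whenever $i<l$. By (\ref{exact}), $\int_{C_{i}}\lambda=a\pm\eps_{i}$, with a sign independent of $i$. So two of the circles, $C_{i}$ and $C_{l}$ with $i<l$, bound an annulus $A$ of area $\eps_{l}-\eps_{i}<\delta^{2}$.

The set $f^{l}(Q)$ meets $\partial A$ exactly in the arc $f^{l}(Q\cap c_{l})$. This arc divides it into two parts, one of which must lie in $A$. But each part has area at least $2\delta\cdot\delta/2=\delta^{2}$. This is a contradiction.
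\end{proof}

The \emph{winding} of a path in a collar is the absolute value of the difference between the values of $\theta$ at the two ends of a lift.

\begin{lem}\label{stretch}
Let $\sigma$ be a side of a free component $Z$ of $U$. There are $n\geq0$ and $\eps,d>0$ such that $V_{\sigma}(\eps)\subset\Omega_{n}$ and the following holds. Let $0<d_{2}<d_{1}\leq d$, and let $c$ be a path in $V_{\sigma}(\eps)$ of winding at least $2$. Then $f^{n}(c)$ has a subpath of winding less than $1$ which lies in the annulus $\{d_{2}\leq y\leq d_{1}\}$ of some side of a component of $S$ and joins its two boundary circles.
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{stretch}]
By Lemma \ref{cut}, there is a largest $n\geq0$ such that $\Omega_{n}$ contains a collar $V_{\sigma}(\eps)$. Then the one-manifold $f^{-n}(S)$ meets every collar of $\sigma$. By Sard's theorem we may assume that it is transverse to $\{y=\eps\}$. Its intersection with $V_{\sigma}(\eps)$ is closed in $V_{\sigma}(\eps)$ and has finitely many boundary points. It contains finitely many circles, since each is mapped onto a different component of $S$. So it has finitely many compact components, and must also have a non-compact one. This gives an embedded ray $R\subset V_{\sigma}(\eps)$, along which $y\to0$, such that $f^{n}(R)$ lies in a component $Z'$ of $S$. Whenever we decrease $\eps$, we replace $R$ by a tail, so that $R$ starts on $\{y=\eps\}$ and stays in $V_{\sigma}(\eps)$.

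By Lemma \ref{free}, $Z$ meets $\Omega_{n+1}$. After decreasing $\eps$, there is therefore a segment $I=\{\theta=\theta_{0},\ 0\leq y\leq\eps\}$ in $\Omega_{n+1}$. The compact set $f^{n}(I)$ misses $S$. In particular $I$ misses $R$.

Next, $Z'$ meets $\Omega_{-n-1}$. Otherwise Lemma \ref{free} gives $k\leq n$ with $Z'\subset\Omega_{-k}$ and $f^{-k}(Z')\subset U$. Since $Z'$ contains $f^{n}(R)$, this forces $k=n$ and $R\subset U$, which is false. So for small $d$ there is a segment $I'=\{\theta=\theta_{1},\ |y|\leq d\}\subset\Omega_{-n-1}$ across $Z'$, and the band $\{|y|\leq d\}$ around $Z'$ misses $f^{n}(I)$. The compact set $f^{-n}(I')$ misses $U$. Decreasing $\eps$ again, we arrange that $f^{n}(V_{\sigma}(\eps))$ misses $I'$.

A lift of $c$ crosses the strip between two consecutive lifts of $I$. A lift of $R$ separates the two sides of that strip. So $c$ meets both $I$ and $R$, and $f^{n}(c)$ joins $Z'$ to a point outside the band. It therefore crosses the annulus $\{d_{2}\leq y\leq d_{1}\}$ on one side of $Z'$. The crossing subpath misses $I'$, so its winding is less than $1$.
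\end{proof}

\begin{prp}\label{nocycle}
If $K_{b}\neq\emptyset$ and there is no cycle, then $\phi^{t}$ has positive topological entropy.
\end{prp}

\begin{proof}[\bf Proof of Proposition \ref{nocycle}]
Let $\rho$ be a side of a component of $S$. As there is no cycle, the sequence $\rho^{+},\rho^{++},\dots$ reaches a side of a free circle. Let $E_{\rho}$ be the composition of the corresponding maps of Lemma \ref{passage}. It is an iterate of $f$ defined on a collar of $\rho$, and it satisfies assertion 1 of that lemma.

Choose $\eps$ and $d$ for which Lemma \ref{stretch} holds for all sides $\sigma$ of free circles, and let $V$ be the union of their collars $V_{\sigma}(\eps)$. Choose $d_{1}\leq d$ such that each $E_{\rho}$ is defined on $V_{\rho}(d_{1})$ and maps it into $V$. Then choose $d_{2}<d_{1}$ such that, for a lift of each $E_{\rho}$,
\[
\min_{y=d_{2}}(\theta'-\theta)\geq\max_{y=d_{1}}(\theta'-\theta)+5 .
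\]
Fix a smooth path $c$ in $V$ of winding $2$. Let $B\subset V$ be the compact union of $c$ and the sets $E_{\rho}(\{d_{2}\leq y\leq d_{1}\})$.

By Lemma \ref{stretch}, every path in $B$ of winding at least $2$ has a subpath which some $E_{\rho}\circ f^{n}$ maps to a path in $B$ of winding at least $4$. By compactness, the flow time of this map is bounded by a constant $C$. The image splits into two paths of winding at least $2$. Repeating this $k$ times, we obtain $2^{k}$ non-overlapping subpaths of $c$ which iterates of $f$ carry, in flow time at most $Ck$, to paths in $B$ of winding at least $2$. The lengths of these paths have a positive lower bound, so Lemma \ref{yomdin} applies.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main} and Corollary \ref{dich}]
By Theorem \ref{twoinf}, a non-degenerate form which does not have exactly two simple orbits has infinitely many. Apply Theorem \ref{book}. If $K_{b}=\emptyset$, then (\ref{quad}) follows from Proposition \ref{open}. If $K_{b}\neq\emptyset$, it follows from Proposition \ref{cycle} when there is a cycle, and from Propositions \ref{nocycle} and \ref{katok} when there is none. The corollary follows since $N\geq N_{+}$.
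\end{proof}

It remains to prove Theorem \ref{sharp}. From here on, contact forms may be degenerate. We start from an integrable form and break its tori of periodic orbits one at a time.

A \emph{twist torus} of $\lambda$ is a torus $\{s=s_{0}\}$ in an open set with coordinates $(s,\theta_{1},\theta_{2})\in(s_{-},s_{+})\times(\R/\Z)^{2}$ in which
\[
\lambda=a_{1}(s)\,d\theta_{1}+a_{2}(s)\,d\theta_{2},\qquad a_{1}'a_{2}''-a_{2}'a_{1}''\neq0 .
\]
The flow on it is linear, with direction $\pm(a_{2}',-a_{1}')$, and this direction has non-zero derivative in $s$. The torus is \emph{rational} if its orbits are closed, and its \emph{period} is then their minimal period $T$. Such a torus is a component of the fixed point set of $\phi^{T}$, so distinct rational twist tori are disjoint.

Call $\lambda$ \emph{tame} if all but finitely many simple orbits lie on twist tori, and the remaining ones, called \emph{isolated}, are non-degenerate together with all their covers. For tame $\lambda$, let $M_{\lambda}(L)$ be the number of isolated orbits of period at most $L$, plus twice the number of rational twist tori of period at most $L$.

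\begin{lem}\label{resolve}
Let $\lambda$ be tame, let $\mathbb{T}$ be a rational twist torus of period $T$, and let $0<\eta\leq1$. There are tame forms $\lambda'$, arbitrarily $C^{\infty}$-close to $\lambda$ and equal to $\lambda$ near its isolated orbits, which have two additional isolated orbits of period at most $2T$ and satisfy
\[
M_{\lambda'}(L)\leq M_{\lambda}((1+\eta)L)+\eta L^{2}\qquad\text{for all }L>0 .
\]
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{resolve}]
After a linear change of the angles and a change of the variable $s$, a neighborhood of $\mathbb{T}$ has coordinates $(\theta,x,y)\in(\R/\Z)^{2}\times[-\delta,\delta]$ in which
\[
\lambda=(T\pm h(y))\,d\theta+(y+y_{0})\,dx,\qquad h(0)=h'(0)=0,\quad h''>0 .
\]
Let $0\leq\chi\leq1$ be smooth, supported in $(-\delta,\delta)$, and equal to $1$ on $[-\delta/2,\delta/2]$. For small $\eps>0$ put
\[
H=h(y)+\eps\chi(y)\sin^{2}\pi x,\qquad\lambda'=(T\pm H)\,d\theta+(y+y_{0})\,dx .
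\]
The kernel of $d\lambda'$ is spanned by $X=\partial_{\theta}\pm(H_{x}\partial_{y}-H_{y}\partial_{x})$. Take $\delta$ and then $\eps$ so small that $\lambda'(X)$ is within a factor $\sqrt{1+\eta}$ of $T$, also for $\eps=0$. Then, for both forms, an orbit in this neighborhood which turns $q$ times in $\theta$ has period within that factor of $qT$.

For small $\eps$, the critical points of $H$ are a minimum $(0,0)$ and a saddle $(1/2,0)$. They give two simple orbits. The second is hyperbolic. The first has rotation angle $\pm\pi\sqrt{2\eps h''(0)}$, and we choose $\eps$ so that this is an irrational multiple of $\pi$. The level $H=\eps$ carries no other periodic orbit. The remaining level curves are circles. They form an upper and a lower family with $H>\eps$, and an inner family with $0<H<\eps$. In each family, let $t(E)$ be the period of the Hamiltonian flow of $H$ on the circle $H=E$. The torus over this circle consists of closed orbits exactly when $t(E)=q/p$ with $p,q\geq1$ coprime, and its simple orbits then turn $q$ times in $\theta$.

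\emph{The upper and lower families.} Let $y_{+}$ be the positive inverse of $h$. In the upper family, for $\eps<E\leq h(\delta/2)$,
\[
t(E)=\int_{0}^{1}\frac{dx}{h'\bigl(y_{+}(E-\eps\sin^{2}\pi x)\bigr)} .
\]
So $t'<0$ there, and $t\to\infty$ as $E\to\eps$. On $[h(\delta/2),h(\delta)]$, the function $t$ converges in $C^{1}$ to $1/h'(y_{+}(E))$ as $\eps\to0$, so again $t'<0$. Thus $t$ takes each value in $[1/h'(\delta),\infty)$ exactly once, just as for $\eps=0$. The lower family behaves in the same way. Hence the tori of closed orbits in these two families correspond bijectively, with the same $q$, to those of $\lambda$ in $0<|y|\leq\delta$.

\emph{The inner family.} By the Morse lemma, the derivative in $e$ of the length of $\{h\leq e\}$ is $b(e)/\sqrt e$, where $b$ is smooth and positive near $0$. Fix constants with $b\geq b_{0}>0$ and $|b'|\leq b_{1}$ there. The derivative in $v$ of the length of $\{\eps\sin^{2}\pi x\leq v\}$ is $1/(\pi\sqrt{v(\eps-v)})$. The period $t(E)$ is the derivative of the area of $\{H\leq E\}$, so it is the convolution of these two functions:
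\[
t(E)=\int_{0}^{1}\frac{b((1-s)E)}{\sqrt{\eps-sE}}\,d\nu(s),\qquad d\nu=\frac{ds}{\pi\sqrt{s(1-s)}} .
\]
It follows that $t\geq b_{0}/\sqrt\eps$ and
\[
t'(E)\geq\int_{0}^{1}\Bigl(\frac{b_{0}}{2\eps}\,s-b_{1}(1-s)\Bigr)\frac{d\nu(s)}{\sqrt{\eps-sE}} .
\]
The measure $\nu$ is invariant under $s\mapsto1-s$, and $(\eps-sE)^{-1/2}$ increases with $s$. So $t'>0$ once $2\eps b_{1}<b_{0}$. Each fraction $q/p$ therefore occurs at most once, and only if $1\leq p\leq q\sqrt\eps/b_{0}$. A torus of period at most $L$ has $q\leq2L/T$. Hence the inner family contains at most $(2L/T)^{2}\sqrt\eps/b_{0}$ such tori, and this is at most $\eta L^{2}/2$ for small $\eps$.

\emph{The new tori are twist tori.} Near one of the circles, take action-angle coordinates $(I,\psi)$, so that $(y+y_{0})\,dx=I\,d\psi+dF$ for a function $F$. Then $\lambda'=\kappa+dF$, where $\kappa=(T\pm H(I))\,d\theta+I\,d\psi$. Since $t'\neq0$, we have $H''(I)\neq0$. On each torus, $\kappa(X)$ is the average of $\lambda'(X)$, so it is positive. Thus $\kappa_{u}=\kappa+u\,dF$ satisfies $\kappa_{u}(X)>0$ for $0\leq u\leq1$. The time-dependent field $-FX/\kappa_{u}(X)$ is tangent to the tori, and its time-one map pulls $\lambda'$ back to $\kappa$. This gives the required coordinates.

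So $\lambda'$ is tame. The two new isolated orbits take the place of $\mathbb{T}$, which was counted twice, and the estimate follows from the counts above.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{sharp}]
Restrict the standard Liouville form of $\mathbb{C}^{2}$ to the star-shaped sphere
\[
|z_{1}|^{4}+\sqrt2\,|z_{1}|^{2}+|z_{2}|^{2}=1 .
\]
This form is invariant under the torus action, so it descends to every lens space. Call the resulting form $\lambda_{0}$. The curve $s\mapsto(s,1-\sqrt2\,s-s^{2})$ has non-zero curvature and meets the axes with slopes $-\sqrt2$ and $-\sqrt6$. So the two coordinate circles are elliptic with irrational rotation numbers, and their complement is a union of twist tori. Each primitive homology class of the torus is realized by the orbits of at most one rational torus, whose period is at least a constant times the norm of the class. Hence $\lambda_{0}$ is tame and $M_{\lambda_{0}}(L)\leq C_{0}L^{2}$ for all $L>0$.

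Given $\lambda_{k}$, let $T_{k}$ be the least period of a rational twist torus; such tori exist at every stage by the proof of Lemma \ref{resolve}. Apply that lemma to a torus of period $T_{k}$, with $\eta=2^{-k}$, to obtain $\lambda_{k+1}$. The constants $C_{k+1}=(1+2^{-k})^{2}C_{k}+2^{-k}$ are bounded by some $C$, so
\begin{equation}\label{uniform}
M_{\lambda_{k}}(L)\leq CL^{2}\qquad\text{for all }k\text{ and }L.
\end{equation}
The $k$-th step creates two isolated orbits of period at most $2T_{k}$, and later steps leave them unchanged. So (\ref{uniform}) forces $T_{k}\to\infty$.

We now specify the size of the perturbations. All orbits of $\lambda_{k}$ of period at most $T_{k}/2$ are non-degenerate. By compactness and the implicit function theorem, $\lambda_{k}$ has a closed $C^{\infty}$-neighborhood $\mathcal{U}_{k}$ of contact forms with the following property: each of their orbits of period at most $T_{k}/2$ is non-degenerate and is the unique continuation of one of these orbits of $\lambda_{k}$. Choose $\lambda_{k+1}$ in the interior of $\mathcal{U}_{0}\cap\dots\cap\,\mathcal{U}_{k}$, and within $2^{-k}$ of $\lambda_{k}$ in a complete metric for the $C^{\infty}$ topology. Then $\lambda_{k}$ converges to a contact form $\lambda_{\infty}\in\bigcap_{k}\mathcal{U}_{k}$, which is non-degenerate because $T_{k}\to\infty$.

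Along each isolated orbit of $\lambda_{k}$, the forms $\lambda_{\infty}$ and $\lambda_{k}$ agree to infinite order. So this orbit is an orbit of $\lambda_{\infty}$ with the same period, and it is its own continuation. It follows that $\lambda_{\infty}$ has infinitely many simple orbits, and that $N(L)\leq M_{\lambda_{k}}(L)\leq CL^{2}$ whenever $L\leq T_{k}/2$. This proves the upper bound for all $L$. The lower bound is Theorem \ref{main}.
\end{proof}

\end{document}
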